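# From an interacting gas to repeated quantum interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quantum particle moves in a dilute gas in three dimensions. The atoms interact with the particle and with one another through repulsive potentials of arbitrary strength. They obey Boltzmann statistics and start in their Gibbs state. We prove from the Schrödinger equation that, at low density $\rho$, this gas acts on the particle as a quantum noise. The reduced state follows, in trace norm, the quantum linear Boltzmann equation of Hornberger and Vacchini, with the exact two-body scattering amplitude. This remains true after any fixed number of interventions on the particle, so the multi-time statistics are those of a quantum Langevin equation. The result holds for $c\log\log(1/\rho)$ mean free times. It implies the classical linear Boltzmann equation for the Wigner function, and diffusion.

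## Contents

I. **Introduction**

II. **The particle and the gas**
- II.1 The Hamiltonian model
- II.2 One collision
- II.3 The Markovian model

III. **From the Gibbs state to a Fock space**
- III.1 Particles and holes
- III.2 The embedding
- III.3 The embedded dynamics

IV. **The cascade of collisions**
- IV.1 Construction
- IV.2 Recollisions
- IV.3 Balance equations

V. **Convergence theorems**
- V.1 Convergence to the Markovian model
- V.2 Linear Boltzmann equation and diffusion

## I. Introduction

In the repeated interaction model, a small system meets independent copies of a piece of environment and never meets the same copy twice. Attal and Pautrat [A-P] proved that this dynamics converges to a quantum Langevin equation in the sense of [H-P] when the Hamiltonian contains three time scales. The independence of the copies, their disappearance after use and the three scales are assumptions of the model.

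The environment that the model most obviously imitates is a dilute gas. But the atoms of a gas are correlated, collide with one another and may come back, and nothing switches their interactions on or off. One would like to know whether the Schrödinger equation alone produces repeated interactions.

For classical hard spheres the corresponding question is settled. A tagged particle in a gas at equilibrium obeys the linear Boltzmann equation [BLLS] and converges to Brownian motion ([BGS], with improved rates in [Fou]).

In quantum mechanics the expected answer is the *quantum linear Boltzmann equation*, a Lindblad equation describing both collisional decoherence and friction ([Hor], [H-V], [V-H]). Its derivations are heuristic, as their authors point out. The rigorous results concern environments without self-interaction:

- a fixed system in an ideal gas ([Dum], [A-L]);
- a particle among weak static obstacles [E-E];
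- a particle coupled to free fields ([Erd], [D-F]).

For an interacting quantum gas at low density, a subseries of the perturbation expansion is known to have the expected limit, for short times and small potentials [BCEP]. The recent work [MNST] concerns weak interactions.

In this article we treat the interacting gas, with no smallness condition on the potentials. Let $\varrho_R(t)$ be the state of the particle when the gas is confined to a region of radius $R$, and let $\varrho(t)$ be the Markovian prediction. Theorem 12 states that

$$
\limsup_{R\to\infty}\|\varrho_R(t)-\varrho(t)\|_1\le e^{-\sqrt{\log(1/\rho)}}\qquad\text{for } t\le c\,\rho^{-1}\log\log(1/\rho).
$$

The particle may be in any superposition of positions, and may be measured or otherwise acted upon at intermediate times.

The proof has three steps. First, a cluster expansion shows that the excitations of the interacting Gibbs state form, very nearly, a Fock space. The generator of the dynamics on that space displays the three time scales of [A-P]. Second, we build an approximate solution in which every excitation collides only with fresh atoms. Its defect is of order $\rho$ per unit time, which is just too large to be neglected. Third, repulsion makes the defects produced at different times almost orthogonal, and this gives the missing gain.

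Several tools are borrowed. The cluster expansion of a quantum gas is due to Ginibre [Gin]. The representation of a Poisson gas by a coherent vector appears in [F-M]. The positive commutator for repulsive potentials goes back to Lavine [Lav]. Lukkarinen and Spohn [L-S] used stationarity to control remainders, and we stop our expansion with their damped form of the partial time integration of [E-Y].

We do not treat Bose or Fermi statistics, attractive or hard-core potentials, or a gas out of equilibrium.

Section II defines the two dynamics to be compared. Section III constructs the Fock space of excitations, and section IV the approximate solution. Section V contains the main theorem and its consequences.

## II. The particle and the gas

### II.1 The Hamiltonian model

We take $\hbar=1$ and atoms of mass $1$, and write $\langle x\rangle=(1+|x|^2)^{1/2}$. The particle has state space $\mathcal H_0=L^2(\mathbb R^3)$, position $X$, momentum $P$ and Hamiltonian $H_0=P^2/2M$.

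The particle–atom potential $V_0$ and the atom–atom potential $V$ are **radial Schwartz functions, nonincreasing in $|x|$**. The gas is confined by $\phi_R(x)=(|x|-R)_+^2$. Its Hamiltonian on $L^2(\mathbb R^{3n})$ is

$$
H^{(n)}=\sum_j\big(-\tfrac12\Delta_j+\phi_R(x_j)\big)+\sum_{j<m}V(x_j-x_m).
$$

It starts in the Gibbs state

$$
\Xi^{-1}\bigoplus_n\frac{z^n}{n!}e^{-\beta H^{(n)}},\qquad z=(2\pi\beta)^{3/2}\rho ,
$$

so that $\rho$ is the density to leading order. The total Hamiltonian is $H_0+H^{(n)}+\sum_jV_0(X-x_j)$.

An *experiment* consists of an auxiliary Hilbert space $\mathcal E$, a unit vector $\psi\in\mathcal E\otimes\mathcal H_0$, times $0<t_1<\dots<t_k$, and contractions $B_1,\dots,B_k$ on $\mathcal E\otimes\mathcal H_0$. We require that $\psi$ and the ranges of the $B_j$ lie in the spectral subspace $|P|\le\rho^{-1/8}$. The case $k=0$ is allowed.

The system starts in the product of $\psi$ and the Gibbs state. It follows the Schrödinger equation, and its state is conjugated by $B_j$ at time $t_j$. We denote by $\varrho_R(t)$ the partial trace over the gas.

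Constants depend only on $M,\beta,V_0,V,k$. Throughout, $\rho$ is small in terms of these.

### II.2 One collision

Let $\mathfrak k=L^2(\mathbb R^6)$, with variable $\xi=(x,x')$. We call $\xi$ a *pair*, made of an atom $x$ and a *hole* $x'$. Put $y=x-x'$, and let $(q,p)$ be the momenta conjugate to the coordinates $(x,y)$. Then

$$
\ell:=-\tfrac12\Delta_x+\tfrac12\Delta_{x'}=q\cdot p+q^2/2 .
$$

The pair describes an atom whose momentum has changed from $p$ to $p+q$. Let $\mu(p)=(\beta/2\pi)^{3/2}e^{-\beta p^2/2}$, and let $g(y)$ have unitary Fourier transform $\mu^{1/2}$. Put

$$
r=x-X,\qquad m_*=\frac M{M+1},\qquad \kappa=m_*\Big(p-\frac PM\Big),\qquad \omega=\frac{|\kappa+q|^2-|\kappa|^2}{2m_*}.
$$

An operator $S:\mathcal H_0\to\mathcal H_0\otimes\mathfrak k$ has *symbol* $S(P;q,p)$ if $(S\psi)(q,p)=e^{-iq\cdot X}S(P;q,p)\psi$. Its norm is $\sup_P\|S(P;\cdot)\|_2$. The operators $rS$, $yS$ and $XS-SX$ have symbols $i\nabla_qS$, $i\nabla_pS$ and $i\nabla_PS$. The operator $S(t)=e^{it(H_0+\ell)}Se^{-itH_0}$ has symbol $e^{it\omega}S$.

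Let $G$ be multiplication by $V_0(r)g(y)$. Its symbol is $\hat V_0(q)\mu(p)^{1/2}$.

On functions of $r$, with $q=-i\nabla_r$, put $\mathcal G_\kappa=i\int_0^\infty e^{-is\omega}ds$. This is convolution with $m_*e^{i(|\kappa||r|-\kappa\cdot r)}/2\pi|r|$.

**Lemma 1.** *The equation $F_\kappa+V_0\mathcal G_\kappa F_\kappa=V_0$ has a unique Schwartz solution. In every Schwartz seminorm, $F_\kappa$ and $\nabla_\kappa F_\kappa$ are bounded and $\nabla_\kappa^2F_\kappa=O(1+1/|\kappa|)$. Moreover $F_\kappa\to V_0$ in $L^1$ as $\kappa\to\infty$.*

**Proof.** Conjugation by $e^{i\kappa\cdot r}$ turns $\mathcal G_\kappa$ into the outgoing free resolvent. On $\langle r\rangle^{-2}L^2$, the product of $V_0$ with that resolvent is compact, is norm continuous in $|\kappa|$, and tends to $0$ at infinity. For $\kappa\ne0$ it does not have the eigenvalue $-1$ ([Agm], [Kat]). The same holds at $\kappa=0$, because $\mathcal G_0>0$ and $V_0\ge0$. So $(1+V_0\mathcal G_\kappa)^{-1}$ is uniformly bounded on this space and tends to $1$.

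Let $F+V_0\mathcal G_\kappa F=\varphi$ with $\varphi$ Schwartz. Since $\|\mathcal G_\kappa F\|_\infty\le C\|\langle r\rangle^2F\|_2$, the function $F$ decays rapidly. A derivative $\partial F$ solves the same equation with right side $\partial\varphi-(\partial V_0)\mathcal G_\kappa F$. By induction the inverse is uniformly bounded on Schwartz space.

The first two $\kappa$-derivatives of the kernel of $\mathcal G_\kappa$ are bounded by $C$ and $C(|r|+1/|\kappa|)$. Differentiating the equation gives the remaining bounds. ∎

A *vertex* is an operator with symbol $\hat F_\kappa(q)\mu(p)^{1/2}m(P,q,p)$, where $m$ is smooth and each of its derivatives is bounded by a polynomial in $(q,p)$. Since $1/|\kappa|$ is locally square integrable, every vertex satisfies

$$
\|\langle r\rangle^2\langle y\rangle^2S\|<\infty, \tag{1}
$$

with a bound involving finitely many derivatives of $m$. The operator $G$ also satisfies (1).

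Let $T$ be the vertex with $m=1$, and put $\Lambda(P)=\iint\mu(p)F_\kappa(r)\,dr\,dp$. This is a convolution of $\mu$ with a bounded function, so all its derivatives are bounded. The equation for $F_\kappa$ gives

$$
G-T=i\int_0^\infty V_0(r)T(-s)\,ds,\qquad \int V_0-\Lambda=i\int_0^\infty G^*T(-s)\,ds. \tag{2}
$$

It also gives $\int\bar F_\kappa=\int V_0|1-\mathcal G_\kappa F_\kappa|^2+\langle F_\kappa,\mathcal G_\kappa F_\kappa\rangle$, and hence

$$
\Gamma:=-2\operatorname{Im}\Lambda=\int_{\mathbb R}T^*T(s)\,ds\ge0 . \tag{3}
$$

For $|\kappa'|=|\kappa|$, the scattering amplitude of $V_0$ is $f_{\rm sc}(\kappa',\kappa)=-m_*\sqrt{2\pi}\,\hat F_\kappa(\kappa'-\kappa)$.

### II.3 The Markovian model

Subscripts $\parallel$ and $\perp$ refer to the direction of $q$. Let $\mathfrak m$ be the $L^2$ space of the variables $(q,p_\perp)$. Define $L:\mathcal H_0\to\mathcal H_0\otimes\mathfrak m$ by the symbol

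$$
L(P;q,p_\perp)=\Big(\frac{2\pi}{|q|}\Big)^{1/2}T\big|_{\omega=0}=-\frac{f_{\rm sc}(\kappa+q,\kappa)\,\mu(p)^{1/2}}{m_*|q|^{1/2}},\qquad p=p_\perp+\frac{P_\parallel}M-\frac q{2m_*}.
$$

In the Heisenberg picture, the quantum linear Boltzmann equation has generator

$$
\mathcal L(A)=i[H_0,A]+\rho\,\big(i\Lambda^*A-iA\Lambda+L^*AL\big). \tag{4}
$$

This is the equation of [V-H], section 2.1, including the energy shift $\rho\operatorname{Re}\Lambda$. It is the master equation of the quantum Langevin equation

$$
dU_t=-i\big((H_0+\rho\Lambda)\,dt+\sqrt\rho\,L\,da^*_t+\sqrt\rho\,L^*da_t\big)U_t
$$

with vacuum noise of multiplicity space $\mathfrak m$.

For a given experiment, let $\varrho(t)$ be obtained from $|\psi\rangle\langle\psi|$ by alternating the predual semigroup of (4) with the conjugations by the $B_j$. This is the state that the Langevin equation predicts.

We shall need to compare $L$ with $T$. Put $L(t)=e^{itH_0}Le^{-itH_0}$ and

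$$
\mathcal R_t(A)=\int_{-\infty}^t\big(T(t)^*AT(s)+T(s)^*AT(t)\big)ds .
$$

**Lemma 2.** *The operator $L$ is bounded, $L^*L=\Gamma$, and $P\mapsto L(P;\cdot)\in\mathfrak m$ is uniformly Hölder of exponent $1/5$. For every contraction $A$ on $\mathcal E\otimes\mathcal H_0$ and every interval $I$,*

$$
\|\mathcal R_t(A)\|\le C,\qquad\Big\|\int_I\big(\mathcal R_t(A)-L(t)^*AL(t)\big)dt\Big\|\le C|I|^{1/2}.
$$

**Proof.** The map $F\mapsto(|q|/2\pi)^{1/2}\int e^{-i\sigma\ell}F\,dp_\parallel$ is unitary from $\mathfrak k$ onto $L^2(\mathbb R,d\sigma;\mathfrak m)$. In this representation $T(s)$ takes at $\sigma$ the value $\tau_\sigma(\sigma-s)$, where $\tau_\sigma(v)=e^{i\sigma H_0}\tau(v)e^{-i\sigma H_0}$ and $\tau(v)$ has symbol

$$
(|q|/2\pi)^{1/2}\int e^{-iv\omega}T\,dp_\parallel .
$$

Since $\partial\omega/\partial p_\parallel=|q|$, two integrations by parts bound this symbol by

$$
C|q|^{1/2}\langle|q|v\rangle^{-3/2}\,\big\|\langle p\rangle(|T|+|\nabla_p^2T|)\big\|_{L^2(dp_\parallel)} .
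$$

As $1/|q|$ is locally square integrable, we get $\|\tau(v)\|\le C\langle v\rangle^{-3/2}$. This bounds $\mathcal R_t$. Fourier inversion gives $L=\int\tau(v)\,dv$.

The $P$-derivative of the symbol of $\tau(v)$ has norm at most $C\langle v\rangle$. Integrating $\min(\langle v\rangle|P-P'|,\langle v\rangle^{-3/2})$ gives the Hölder bound.

Finally,

$$
\int_I\mathcal R_t(A)\,dt=\iint dv\,dv'\int_{I+\min(v,v')}\tau_\sigma(v)^*A\,\tau_\sigma(v')\,d\sigma .
$$

The integral of $L(t)^*AL(t)$ is the same expression with $I$ unshifted. The difference is at most

$$
C\iint\langle v\rangle^{-3/2}\langle v'\rangle^{-3/2}\min(|I|,|v|+|v'|)\,dv\,dv'\le C|I|^{1/2}.
$$

Taking $A=1$ and $|I|\to\infty$ gives $L^*L=\Gamma$, by (3). ∎

## III. From the Gibbs state to a Fock space

### III.1 Particles and holes

Let $\mathcal F$ be the symmetric Fock space over $\mathfrak k$, with vacuum $\Omega$. The Gibbs state is purified by the vector $\Omega_\beta\in\mathcal F$ whose $n$-pair component is

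$$
\Xi^{-1/2}(z^n/n!)^{1/2}\,e^{-\beta H^{(n)}/2}(x_1,\dots,x_n;x_1',\dots,x_n').
$$

It is annihilated by $\mathbf H_{\rm gas}=H^{(n)}(x)-H^{(n)}(x')$. Put $\mathbf H=H_0+\mathbf H_{\rm gas}+\sum_jV_0(X-x_j)$. Let $\Phi_R(t)$ be obtained from $\psi\otimes\Omega_\beta$ by the evolution $e^{-it\mathbf H}$ and the interventions $B_j$. Its reduced state is $\varrho_R(t)$.

A function of the particle and $n$ pairs has $2n+1$ position variables $x_a$, which we call *lines*. The particle (line $0$) and the atoms $j$ are positive lines. The holes $j'$ are negative lines. For $a\neq b$ put $w_{ab}=\langle x_a-x_b\rangle^{-2}$. Put also

$$
H_f=H_0+\sum_j\ell_j,\qquad U=\sum_jV_0(X-x_j)+\sum_{j<m}\big(V(x_j-x_m)-V(x_j'-x_m')\big).
$$

Each line $l$ has operators $G_l,T_l$, which create a pair numbered $n+1$, and operators $\Lambda_l,\Gamma_l$.

- For line $0$ they are those of section II.2.
- For an atom they are the same, with $(M,V_0)$ replaced by $(1,V)$.
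- For a hole, $G_l,T_l,\Lambda_l$ are minus the complex conjugates of those of an atom, with the two members of the new pair exchanged, and $\Gamma_l=-2\operatorname{Im}\Lambda_l$.

Let $U_l$ be the term of $U$ that couples $l$ to the pair $n+1$. Then (1)–(3) hold for every line, with $U_l$ in place of $V_0$.

Let $J$ be $\sqrt{n!}$ times the symmetrization over pairs. Define pair creation operators on $\mathcal H_0\otimes\mathcal F$ by $\mathsf GJ=J\sum_lG_l$ and $\mathsf TJ=J\sum_lT_l$. Define $\mathsf Q$ in the same way from multiplication by $U_l\,u(\xi_{n+1},\xi_{n+2})$. The function $u$ is given in the next subsection. The effective generator will be

$$
\mathbb H=(H_f+U)+\sqrt\rho\,(\mathsf G+\mathsf G^*)+\rho\Big(\int V_0+\mathsf Q\Big). \tag{5}
$$

In the time unit $1/\rho$, its three groups of terms have the three scales of the Hamiltonian (15) of [A-P], with $h=\rho$.

We fix the parameters

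$$
\lambda=\log\frac1\rho,\qquad N=\lceil\lambda^{4/5}\rceil,\qquad K=e^{\lambda^{1/3}},\qquad t_*=\frac{\log\lambda}{5\Gamma_*\rho},
$$

where $\Gamma_*=1+\|\Gamma_0\|+2\|\Gamma_1\|$. We write $a\lesssim b$, or $a=\tilde O(b)$, if $\|a\|\le\exp(C\lambda^{9/10})\,b$. The hidden factor is $\rho^{-o(1)}$. It absorbs $N^{CN}$, $e^{CN\rho t_*}$ and $K^C$, and so all the combinatorial factors below.

### III.2 The embedding

Consider paths $\gamma:[0,\beta/2]\to\mathbb R^3$, with ends $\xi(\gamma)=(\gamma(0),\gamma(\beta/2))$. Let $\nu_\xi$ be the unnormalized Wiener measure of paths with ends $\xi$, multiplied by $(2\pi\beta)^{3/4}\exp(-\int\phi_R(\gamma))$. Put $d\gamma=d\xi\,\nu_\xi(d\gamma)$. The mass $g_R(\xi)$ of $\nu_\xi$ increases to $g(x-x')$ as $R\to\infty$. Put

$$
\chi(\gamma,\tilde\gamma)=e^{-\int_0^{\beta/2}V(\gamma(s)-\tilde\gamma(s))ds}-1\in[-1,0],\qquad u_R(\xi,\tilde\xi)=\iint\chi\,d\nu_\xi\,d\nu_{\tilde\xi}.
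$$

Let $u=\lim_R u_R$. Writing each path as a segment plus a Brownian bridge shows that $u$ is a Schwartz function of the differences of its four arguments. Dropping $\phi_R$ and using translation invariance, we also have

$$
\sup_\gamma\int|\chi(\gamma,\tilde\gamma)|\,d\tilde\gamma\le\tfrac\beta2\|V\|_1\|g\|_1 . \tag{6}
$$

We use three facts.

*Mayer expansion* ([Uel], [Pen]). Let $\pi$ be a finite complex measure. Let $\zeta$ be a symmetric function with values in $[-1,0]$ such that $\sup_a\int|\zeta(a,b)|\,d|\pi|(b)\le1/e$. Then

$$
\sum_n\frac1{n!}\int\prod_{j<m}(1+\zeta_{jm})\,d\pi^n=\exp\sum_{n\ge1}\frac1{n!}\int\varphi_n\,d\pi^n,\qquad|\varphi_n|\le\sum_{\rm trees}\ \prod_{\rm edges}|\zeta| ,
$$

where $\varphi_n$ is the sum of $\prod_{\rm edges}\zeta$ over connected graphs.

*Tree rule.* Take a connected graph with $m$ sites $\xi_j$ and $O(m)$ edges, each site carrying at most two paths. Each edge is a factor $|\chi|$, or a rapidly decaying function of the distance between one coordinate of each site. Choose a nonempty set of roots such that all other sites carry a path. Fix the roots, possibly with one of their paths, and integrate over everything else. The result is at most $C^m$.

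To see this, keep a spanning forest with one root in each tree and bound the other edges by constants. Then integrate from the leaves, using (6) and $g\in L^1\cap L^\infty$.

*Schur test.* If both marginals of the absolute value of a measure kernel have density at most $C$, the kernel defines an operator of norm at most $C$ on $L^2$.

We now introduce five species of objects $\sigma$, each having ends $\xi(\sigma)$. The first consists of *background* paths. The other four are *sources*: bare points $\xi$, and three species of marked paths with strengths $\alpha_1,\alpha_2,\alpha_3\in[0,1]$.

Let $\chi(\sigma,\tilde\sigma)$ be $\chi$ between two background paths, $\alpha_j\chi$ between a background path and a marked one, and $0$ otherwise. For an $L^2$ function $\eta$ on the sources, let $\mathsf m=\eta$ on the sources and $\mathsf m=\sqrt\rho$ on the background. Put

$$
E(\eta)=\Xi^{-1/2}\sum_n\frac1{n!}\int\prod_{j<m}\big(1+\chi(\sigma_j,\sigma_m)\big)\prod_j\mathsf m(\sigma_j)\,a^*(\xi(\sigma_j))\,d\sigma_j\ \Omega .
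$$

If $\eta=f\in\mathfrak k$ lives on bare points, the Feynman–Kac formula gives $E(f)=e^{a^*(f)}\Omega_\beta$.

Put $Z(\eta)=\langle\Omega_\beta,E(\eta)\rangle$. Let $\varepsilon(\eta)$ be the exponential vector in the Fock space over the sources. Define $\widehat{\mathcal W}$ by

$$
\widehat{\mathcal W}\varepsilon(\eta)=E(\eta)/Z(\eta),
$$

an identity read degree by degree in $\eta$. Let $\mathcal W$ be its restriction to $\mathcal F$. Thus $\mathcal W\Omega=\Omega_\beta$.

**Lemma 3.** *On vectors with at most $4N$ quanta, uniformly in $R$ and in the strengths,*

$$
\|\widehat{\mathcal W}\|\lesssim1,\qquad\|\mathcal W^*\mathcal W-1\|\lesssim\rho .
$$

**Proof.** Call *polymer* a couple $(\sigma',\sigma)$ with the same ends, and give it the weight $\overline{\mathsf m'(\sigma')}\,\mathsf m(\sigma)$. Then $\Xi\langle E(\eta'),E(\eta)\rangle$ is a partition function of polymers, with

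$$
1+\zeta=(1+\chi(\sigma_1',\sigma_2'))(1+\chi(\sigma_1,\sigma_2)).
$$

By (6), the Mayer expansion applies for small $\rho,\eta,\eta'$. The clusters without sources cancel $\Xi$, and

$$
\langle E(\eta'),E(\eta)\rangle=\exp\sum_{j+m\ge1}\frac{c_{jm}(\bar\eta'^{\otimes j},\eta^{\otimes m})}{j!\,m!}. \tag{7}
$$

Division by $\overline{Z(\eta')}Z(\eta)$ removes exactly the terms with $j=0$ or $m=0$.

Let $j,m\ge1$. A cluster contributing to $c_{jm}$ has at most $j+m$ polymers containing a source, and some number $d$ of others. Apply the tree rule twice, taking as roots the left sources and then the right sources. By the Schur test, $c_{jm}$ is an operator of norm at most

$$
(j+m)^{C(j+m)}\sum_d\frac{(C\rho)^d}{d!}(j+m+d)^{j+m+d}\le(j+m)^{C'(j+m)}.
$$

There is a further factor $\sqrt\rho$ for each polymer made of a source and a background path. Expanding the exponential gives the first bound.

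If the sources are bare points $f',f$, a polymer made of two sources interacts with nothing, and contributes $\langle f',f\rangle$. Every other cluster with $j,m\ge1$ has at least two factors $\sqrt\rho$. This gives the second bound. ∎

### III.3 The embedded dynamics

Define $\mathbb H_R$ like (5), with the following changes. Replace $\ell$ by $\ell_R=\ell+\phi_R(x)-\phi_R(x')$, and $g,u$ by $g_R,u_R$. Replace $\int V_0$ by the multiplication operator $\sum_l\int U_l\,g_R(\xi_{n+1})^2d\xi_{n+1}$. Write $H_{f,R}$ for the free part.

**Lemma 4.** *If $F$ has at most $3N$ pairs and lies in the domain of $H_{f,R}$, then uniformly in $R$,*

$$
\|(\mathbf H\mathcal W-\mathcal W\mathbb H_R)F\|\lesssim\rho^{3/2}\|F\|+\rho\max_{a\ne b}\|w_{ab}F\| .
$$

**Proof.** It is enough to compute on $E(f)$, degree by degree, with $f\in C_c^\infty$, since the tensor powers of such $f$ span a core.

Let $\partial_\sigma$ denote differentiation in $\eta(\sigma)$, evaluated at $\eta=f$. We write $\partial_\xi$ for a bare point and $\partial_\gamma^\alpha$ for a marked path of strength $\alpha$. Note that $\partial^0_\gamma=\partial_{\xi(\gamma)}$. Put $v(\xi,\tilde\xi)=V(x-\tilde x)-V(x'-\tilde x')$. Since $\mathbf H_{\rm gas}\Omega_\beta=0$,

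$$
\mathbf H_{\rm gas}E(f)=\Big[\int(\ell_Rf)\partial_\xi+\frac12\iint v\,f(\xi)f(\tilde\xi)\,\partial_\xi\partial_{\tilde\xi}+\int f(\xi)\,\partial_\xi\,\mathcal P(v(\xi,\cdot))\Big]E, \tag{8}
$$

$$
\sum_jV_0(X-x_j)\,E(f)=\Big[\int V_0(X-x)f(\xi)\,\partial_\xi+\mathcal P(V_0(X-\cdot))\Big]E . \tag{9}
$$

Here $\mathcal P(\varphi)=\sqrt\rho\int\varphi(\xi(\gamma))\,\partial^1_\gamma\,d\gamma$ is the potential due to the background.

*Step 1: expansion of $\mathcal P$.* Differentiating the strengths singles out one background path:

$$
\frac d{ds}\prod_j\partial_{\gamma_j}^{s\alpha_j}E=\sqrt\rho\int\Big(\frac d{ds}\prod_j\big(1+s\alpha_j\chi(\gamma_j,\gamma)\big)\Big)\,\partial^1_\gamma\prod_j\partial_{\gamma_j}^{s\alpha_j}E\;d\gamma .
$$

Integrate over $s\in[0,1]$, first with one marked path and then with two. We obtain

$$
\mathcal P(\varphi)=\sqrt\rho\int\varphi\,g_R\,\partial_\xi+\rho\iint\varphi(\xi)\,u_R(\xi,\tilde\xi)\,\partial_\xi\partial_{\tilde\xi}+\rho^{3/2}\mathcal P_3 . \tag{10}
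$$

The remainder $\mathcal P_3$ is an average, over the strengths, of third derivatives in marked paths. Their kernels are bounded by

$$
|\varphi(\xi(\gamma_1))|\,|\chi(\gamma_1,\gamma_2)|\,\big(|\chi(\gamma_1,\gamma_3)|+|\chi(\gamma_2,\gamma_3)|\big).
$$

*Step 2: division by $Z$.* For a set $I$ of derivatives, the Leibniz rule gives

$$
Z^{-1}\partial_IE=\sum_{I'\subset I}\big(Z^{-1}\partial_{I\setminus I'}Z\big)\ \widehat{\mathcal W}\prod_{\sigma\in I'}a^*(\sigma)\,\varepsilon(f).
$$

We say that the derivatives in $I'$ *survive* and that the others are *contracted*. Each factor $f(\xi)$ acts on $\varepsilon(f)$ as an annihilation operator. In (8), the terms with no survivor add up to a multiple of $\langle\Omega_\beta,\mathbf H_{\rm gas}E(f)\rangle$, which is zero.

By (7), $Z^{-1}\partial_{I\setminus I'}Z$ is a sum of products of clusters. Each cluster contains a contracted derivative, and possibly some factors $f$. Each of these sites carries a background path, hence a factor $\sqrt\rho$. The simplest cluster is $\sqrt\rho\,g_R(\xi)$.

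Every remaining term of (8) is therefore a connected kernel with at least one annihilated site and one created site. A site without a path is both annihilated and created. So the tree rule and the Schur test bound the term uniformly in $R$. The same holds for all the terms of (9), where $X$ serves as a root.

*Step 3: sorting by powers of $\rho$.*

- The terms without $\mathcal P$ and without contraction give $H_{f,R}-H_0+U$.
- With one contraction, they give $\sqrt\rho\,\mathsf G^*$ from the simplest cluster. The other clusters give terms of order at most $\rho$ in which a potential acts directly on $F$. Dividing that potential by $w_{ab}$ leaves a rapidly decaying edge, so these terms are $\tilde O(\rho\max\|w_{ab}F\|)$.
- The first term of (10) gives $\sqrt\rho\,\mathsf G$ if nothing is contracted.
- If its own derivative is contracted, it gives $\rho$ times the multiplication operator in $\mathbb H_R$, up to $\tilde O(\rho^{3/2})$.
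- If instead the preceding $\partial_\xi$ in (8) is contracted, it gives a term of order $\rho$ in which $g_R(\xi)$ acts directly on $F$, up to $\tilde O(\rho^{3/2})$. This is again $\tilde O(\rho\max\|w_{ab}F\|)$.
- The second term of (10) gives $\rho\mathsf Q+\tilde O(\rho^{3/2})$, and the third gives $\tilde O(\rho^{3/2})$.

Lemma 3 bounds $\widehat{\mathcal W}$ in all the error terms. ∎

**Corollary 5.** *Let $F(t)$, $t\in I=[s,s']$, have at most $3N$ pairs, with $e^{itH_f}F(t)$ of class $C^1$. Then*

$$
\begin{aligned}
\limsup_{R\to\infty}\|e^{-i(s'-s)\mathbf H}\mathcal WF(s)-\mathcal WF(s')\|\le{}&2\int_I\|(\mathbb H-i\partial_t)F\|\\
&+\tilde O\Big(\int_I\rho^{3/2}\|F\|+\rho\max\|w_{ab}F\|\Big).
\end{aligned}
$$

**Proof.** Put $F_R(t)=e^{-itH_{f,R}}e^{itH_f}F(t)$. Differentiate $e^{it\mathbf H}\mathcal WF_R(t)$ by Lemma 4. The free parts cancel, so the resulting formula holds without a domain condition, by density.

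As $R\to\infty$, $e^{-itH_{f,R}}\to e^{-itH_f}$ strongly. By dominated convergence, $\mathbb H_R-H_{f,R}\to\mathbb H-H_f$ strongly and boundedly; the constants $\pm\int V$ of atoms and holes cancel. Since $\|\mathcal W\|\le2$, the estimate follows. ∎

## IV. The cascade of collisions

### IV.1 Construction

From now on $t\le t_*$. Put $D=\sum_l\Lambda_l$. Define $\Psi=(\Psi_n)_{0\le n\le2N}$ by $\Psi(0)=\psi\otimes\Omega$ and

$$
i\partial_t\Psi_n=\big(H_f+\rho D-i\rho K1_{n>N}\big)\Psi_n+\sqrt\rho\,\mathsf T\Psi_{n-1}, \tag{11}
$$

with $B_j$ applied at time $t_j$. In (11), every line collides with fresh atoms only. The artificial damping $K$ serves to stop the cascade.

A *history* is a sequence $h=(l_1,\dots,l_n)$, where $l_m$ is the line that creates the pair $m$. The *outputs* of collision $m$ are the lines $l_m,m,m'$. We have $\Psi_n=J\sum_h\Psi_h$, with

$$
\Psi_h(t)=(-i\sqrt\rho)^ne^{-it(H_f+\rho D)}\int_{0<s_1<\dots<s_n<t}\varphi(s)\,S_n(s_n)\cdots S_1(s_1)\psi\,ds. \tag{12}
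$$

Here $S_m=e^{i\rho s_mD}T_{l_m}e^{-i\rho s_mD}$ is a vertex, with bounds $Ce^{C\rho t_*}$. The scalar $\varphi$ equals $1$ for $n\le N$, and $e^{-\rho K(t-s_{N+1})}$ otherwise.

The operators $B_j$, conjugated by $e^{it_j(H_0+\rho\Lambda)}$, are inserted in (12) at their chronological places. After splitting the domain into at most $(n+1)^k$ parts, we may regard these places as fixed.

**Lemma 6.** *For distinct lines $a,b,c$,*

$$
\|w_{ab}\,e^{-isH_f}w_{ac}\|\le C\langle s\rangle^{-3/2}. \tag{13}
$$

*If $S_s$ are vertices of one line whose norms (1) are at most $1$, then for arbitrary vectors $F_s$,*

$$
\Big\|\int S_s(s)F_s\,ds\Big\|^2\le C\int\|F_s\|^2ds . \tag{14}
$$

**Proof.** In (13), move the free evolution of $b$ to the right and that of $c$ to the left. For fixed $x_b,x_c$, the kernel of the free evolution of $a$ is bounded by $C|s|^{-3/2}$, and $\langle x\rangle^{-2}\in L^2$. This proves (13).

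Applied to the three outputs, (13) gives $\|S_{s'}(s')^*S_s(s)\|\le C\langle s-s'\rangle^{-3/2}$. The Schur test then gives (14). ∎

Let $t_-$ be the last intervention time before $t$, or $0$ if there is none.

**Lemma 7.** *We have $\|\Psi_h\|\lesssim1$, $\|\Psi_{2N}\|\lesssim\rho^2$, and, in Sobolev norm, $\|\Psi_h\|_{H^{16}}\lesssim\rho^{-2}$. For $0\le s<t-t_-$,*

$$
\|\Psi_h(t-s)-e^{isH_f}\Psi_h(t)\|\lesssim(\rho s)^{1/2}. \tag{15}
$$

**Proof.** Apply (14) to the vertices of (12), from left to right. This gives $\|\Psi_h\|\lesssim\rho^{n/2}\|\varphi\|_2\lesssim1$. For $n=2N$ we have $\|\varphi\|_2^2\le t^N(\rho K)^{-N}$, and $K^{-N/2}\le\rho^2$.

For the Sobolev bound, commute a monomial in the momenta to the right. At a vertex it produces factors $q$ or $p$, which preserve the class of vertices. A factor $P$ that reaches $\psi$ or some $B_j$ costs at most $\rho^{-1/8}$.

Finally, (15) follows from the Duhamel formula for $\Psi_h$ on $[t-s,t]$ and (14). ∎

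### IV.2 Recollisions

The next lemma says that two lines are close only if they have just collided. Put

$$
\delta(t)=\sqrt\rho\,\langle t-t_-\rangle^{-1/2}.
$$

Then $\rho\lesssim\delta(t)$, $\int_0^{t_*}\delta\lesssim1$ and $\int_0^{t_*}\delta^2\lesssim\rho$.

**Lemma 8.** *Let $A$ be a contraction on $\mathcal E\otimes\mathcal H_0$. Let $h=(h',l)$ be a history of length $n$, and let $a\ne b$ be two of its lines.*

*(i) If $a,b$ are not both outputs of collision $n$, then $\|w_{ab}A\Psi_h(t)\|\lesssim\rho$.*

*(ii) If they are, then*

$$
w_{ab}A\Psi_h(t)=-i\sqrt\rho\int_0^\infty w_{ab}A\,T_l(-s)\Psi_{h'}(t)\,ds+\tilde O(\delta(t)).
$$

*In all cases $\|w_{ab}\Psi_h(t)\|\lesssim\sqrt\rho$.*

**Proof.** Treat $A$ as one more intervention, at time $t$. The operator $e^{-i\rho tD}$ is a product of smooth Fourier multipliers, so $\|w_{ab}e^{-i\rho tD}w_{ab}^{-1}\|\lesssim1$. For upper bounds it is thus enough to apply $w_{ab}(t)=e^{itH_f}w_{ab}e^{-itH_f}$ to the integral in (12).

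*The basic estimate.* Suppose $a\ne0$, and let $m$ be the last collision having $a$ as an output. Each output of $m$ has a *family*: itself, the lines it creates later, the lines that these create, and so on. The three families are disjoint, and that of $a$ is $\{a\}$. Choose an output $c\ne a$ whose family does not contain $b$.

Fix $s_m=s$. The factors to the left of $S_m$ split into two commuting groups. The group $\mathcal C$ acts on the family of $c$; it includes the interventions if line $0$ belongs to that family. The group $\mathcal D$ contains the rest. Now $\mathcal C$ commutes with $w_{ab}(t)$, and $\mathcal D$ commutes with $w_{ac}(s)$. Hence

$$
w_{ab}(t)\,\mathcal C\,\mathcal D\,S_m(s)=\mathcal C\,\big[w_{ab}(t)w_{ac}(s)\big]\,\mathcal D\,\big[w_{ac}(s)^{-1}S_m(s)\big].
$$

Bound the brackets by (13) and (1). Integrate over all the other times by (14), from left to right. The contribution of $s_m=s$ is then

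$$
\lesssim\sqrt\rho\,\langle t-s\rangle^{-3/2}\,ds . \tag{16}
$$

If $m<n$, there is a further factor $(\rho(t-s))^{1/2}$, because $s_n\in(s,t)$. The integral over $s$ is then $\lesssim\rho$.

*Proof of (i).* The basic estimate covers every case but one, up to exchanging $a$ and $b$. In the remaining case $a$ is an output of collision $n$, while $b=0$ is not. Then $l\neq0$. Let $m<n$ be the last earlier collision with $l$ as an output. Let $c\neq l$ be an output of $m$ whose family does not contain $0$.

Let $Y$ be the sum of the positions of the two outputs of $n$ having the sign of $l$, minus the position of the third. Under $H_f$, $Y$ moves as a free particle of mass $\pm1$, independently of the relative coordinates of these three lines. Since $x_a-Y$ is such a coordinate, the proof of (13) gives

$$
\|w_{a0}(t)\,\langle Y(s)-x_c(s)\rangle^{-2}\|\le C\langle t-s\rangle^{-3/2}.
$$

For a vertex $S$ of an atom, $S'=YS-Sx_l$ has symbol $i(\nabla_P+\nabla_p)S$. This is again a vertex, because $\kappa=(p-P)/2$. The case of a hole follows by conjugation. Conservation of momentum gives

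$$
Y(s)S(s_n)-S(s_n)x_l(s)=S'(s_n).
$$

So the weight $\langle Y(s)-x_c(s)\rangle^2$ can be moved through $S_n$. It leaves a finite sum of vertices times polynomials of degree at most two in $x_l(s)-x_c(s)$. These polynomials commute with the rest of $\mathcal D$ and are absorbed by $S_m$, by (1). We conclude as before.

*Proof of (ii).* We may take $a\ne0$. Let $c$ be the third output. The operator $A$ commutes with one of the two weights, so $\|w_{ab}Ae^{-isH_f}w_{ac}\|\le C\langle s\rangle^{-3/2}$.

By (16), the part $s_n<t_-$ of the left side is $\tilde O(\delta(t))$. So is the part $s>t-t_-$ of the integral on the right. The remaining difference is

$$
-i\sqrt\rho\int_0^{t-t_-}w_{ab}Ae^{-isH_f}\Big[e^{-i\rho sD-\rho sK1_{n>N}}T_l\Psi_{h'}(t-s)-T_le^{isH_f}\Psi_{h'}(t)\Big]ds .
$$

By (1) and (15), $w_{ac}^{-1}$ times the bracket is $\tilde O((\rho s)^{1/2})$. The difference is therefore $\tilde O(\rho)$. The last assertion follows from (i) and (ii). ∎

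**Lemma 9.** *For $S=G$ or $S=T$, for $1\le n\le2N$ and for $A$ as above,*

$$
\mathsf S^*A\Psi_n(t)=-i\sqrt\rho\sum_l\int_0^\infty S_l^*A\,T_l(-s)\,ds\ \Psi_{n-1}(t)+\tilde O(\delta(t)).
$$

**Proof.** We have $\mathsf S^*AJ\Psi_h=J\sum_m\sum_{l\neq m,m'}S_{l,m}^*A\Psi_h$, where $S_{l,m}^*$ absorbs the pair $m$ into the line $l$. By (1), it is a bounded operator times $w_{ab}$, for any two lines $a,b$ among $l,m,m'$.

Unless $(l,m)=(l_n,n)$, we can choose $a,b$ so that Lemma 8(i) applies. The term $(l_n,n)$ is given by Lemma 8(ii). Summing over $h$ proves the formula. ∎

### IV.3 Balance equations

For a contraction $A$ on $\mathcal E\otimes\mathcal H_0$, write $\langle A\rangle_n=\langle\Psi_n,e^{-itH_0}Ae^{itH_0}\Psi_n\rangle$, and $\langle A\rangle_{-1}=0$. We use the same notation for $\Gamma'A$, where $\Gamma'=\sum_{l\ne0}\Gamma_l$.

**Proposition 10.** *Between interventions, for $n\le2N$,*

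$$
\begin{aligned}
\frac d{dt}\langle A\rangle_n={}&\rho\,\big\langle i\Lambda^*A-iA\Lambda-\Gamma'A-2K1_{n>N}A\big\rangle_n\\
&+\rho\,\big\langle\mathcal R_t(A)+\Gamma'A\big\rangle_{n-1}+\tilde O(\sqrt\rho\,\delta(t)).
\end{aligned}
$$

**Proof.** Put $A_t=e^{-itH_0}Ae^{itH_0}$. The first term of (11) gives the first line. The second term gives

$$
i\sqrt\rho\,\langle\Psi_{n-1},\mathsf T^*A_t\Psi_n\rangle-i\sqrt\rho\,\langle\mathsf T^*A_t^*\Psi_n,\Psi_{n-1}\rangle .
$$

Apply Lemma 9 to both. Line $0$ contributes $\mathcal R_t(A)$. For $l\ne0$, the operator $A$ commutes with $T_l$, and the contribution is $\Gamma_lA$ by (3). ∎

**Lemma 11.** *We have $\|\Psi(t)\|\le2$ and $\sum_{n\ge N}\|\Psi_n(t)\|^2\le\exp(-\lambda^{3/5}/3)$.*

**Proof.** Put $\pi_n=\|\Psi_n\|^2$ and $j_n=\rho\langle\Gamma_0+\Gamma'\rangle_n$. Then $0\le j_n\le\rho\Gamma_*(n+1)\pi_n$. Proposition 10 with $A=1$ gives

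$$
\pi_n'\le j_{n-1}-j_n+\tilde O(\sqrt\rho\,\delta(t)).
$$

Interventions do not increase $\pi_n$.

Let $b(t)=(1-\frac12e^{-\rho\Gamma_*t})^{-1}$, so that $b(0)=2$ and $b'=-\rho\Gamma_*b(b-1)$. The derivative of $\sum_{n\le N}b^{n+1}\pi_n$ is then at most $\tilde O(\sqrt\rho\,\delta(t))$. This sum therefore stays below $3$. Since $e^{-\rho\Gamma_*t_*}=\lambda^{-1/5}$, we get $\pi_N\le3\exp(-\lambda^{3/5}/2)$.

Summing the differential inequality over $n>N$ gives $\sum_{n>N}\pi_n\le\int_0^tj_N+\tilde O(\sqrt\rho)$. ∎

## V. Convergence theorems

### V.1 Convergence to the Markovian model

**Theorem 12.** *Let $M,\beta>0$, and let $V_0,V$ be radial Schwartz functions, nonincreasing in $|x|$. There is $c>0$ such that the following holds for every $k\ge0$ and all sufficiently small $\rho$. For every experiment with $k$ interventions and every $t\le c\,\rho^{-1}\log\log(1/\rho)$,*

$$
\limsup_{R\to\infty}\|\varrho_R(t)-\varrho(t)\|_1\le e^{-\sqrt{\log(1/\rho)}} .
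$$

**Remarks**

- The estimate is uniform in $\mathcal E$, $\psi$, the $B_j$ and the $t_j$. For an arbitrary initial vector, a cutoff in momentum adds $C\|1_{|P|>\rho^{-1/8}}\psi\|$ to the error.
- The Markovian model does not depend on $V$, although each atom suffers collisions on the same time scale as the particle.
- The theorem shows that (4) is correct. It does not say that (4) is the only generator with this property.

We need one more estimate, and it is here that the potentials must be monotone. On $n\le3N$ pairs, write $H_f+U=H^+-H^-$, where $H^+\ge0$ acts on the positive lines and $H^-\ge0$ on the negative ones. Let $\Pi$ be the spectral projection on $H^++H^-\le\rho^{-1/2}$.

**Lemma 13.** *If the lines $a\ne b$ have the same sign, then*

$$
\Big\|\Pi\int e^{is(H_f+U)}w_{ab}^2F_s\,ds\Big\|\lesssim\rho^{-1/8}\Big(\int\|F_s\|^2ds\Big)^{1/2}.
$$

**Proof.** Since $H^+$ and $H^-$ act on different variables, we may consider one of them. Write it as

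$$
H=\sum_a-\frac{\Delta_a}{2m_a}+\sum_{a<b}V_{ab}(x_a-x_b),\qquad m_a>0 .
$$

Put $\Theta=\sum_{a<b}m_am_b\langle x_a-x_b\rangle$ and $\vartheta(x)=\sum_bm_b\langle x-x_b\rangle$. Both are convex, and $m_a^{-1}\nabla_a\Theta=\nabla\vartheta(x_a)$. The double commutator $i[H,i[H,\Theta]]$ is the sum of three terms.

- The first is the quadratic form of the Hessian of $\Theta$ in the velocities. It is nonnegative.
- The second is $-\sum_{a<b}\nabla V_{ab}(x_a-x_b)\cdot(\nabla\vartheta(x_a)-\nabla\vartheta(x_b))$. It is nonnegative, because $\vartheta$ is convex and $-\nabla V_{ab}(x)$ is a nonnegative multiple of $x$.
- The third is $-\frac14(\sum_a\Delta_a/m_a)^2\Theta$. Since $-\Delta^2\langle x\rangle=15\langle x\rangle^{-7}$, it is at least $C^{-1}\sum_{a<b}w_{ab}^4$.

Moreover $|\langle\varphi,i[H,\Theta]\varphi\rangle|\le CN^2\|\varphi\|\,\|H^{1/2}\varphi\|$. Integrating in time gives

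$$
\int\|w_{ab}^2e^{-is(H_f+U)}\Pi\varphi\|^2ds\lesssim\rho^{-1/4}\|\varphi\|^2 .
$$

The statement is the dual inequality. ∎

**Proposition 14.** *For $t\le t_*$,*

$$
\limsup_{R\to\infty}\|\Phi_R(t)-\mathcal W\Psi(t)\|\le\exp(-\lambda^{3/5}/7).
$$

**Proof.** By (5) and (11), $(\mathbb H-i\partial_t)\Psi=\Delta_1+\Delta_2+i\rho K1_{n>N}\Psi$, where

$$
\Delta_1=\sum_{n=1}^{2N}\big(U\Psi_n+\sqrt\rho\,(\mathsf G-\mathsf T)\Psi_{n-1}\big)+\rho\mathsf Q\Psi,
$$

$$
\Delta_2=\sqrt\rho\,\mathsf G^*\Psi+\rho\Big(\int V_0-D\Big)\Psi+\sqrt\rho\,\mathsf G\Psi_{2N}.
$$

By Lemma 9, the second identity in (2) and the bound on $\Psi_{2N}$, we have $\|\Delta_2\|\lesssim\sqrt\rho\,\delta(t)$. Its time integral is $\tilde O(\sqrt\rho)$.

For $\Delta_1$, consider a history $h=(h',l)$. Exactly one term of $U$ joins two outputs of its last collision, namely $U_l$. By the first identity in (2) and Lemma 8(ii), the main part of $U_l\Psi_h$ cancels $\sqrt\rho\,(G_l-T_l)\Psi_{h'}$. All other terms of $U$ fall under Lemma 8(i). Each term of $\mathsf Q$ also has a potential as its left factor.

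Since the potentials decay rapidly, it follows that

$$
\Delta_1=\sum_{a,b\text{ of the same sign}}w_{ab}^2\,\Delta_{ab},\qquad\|\Delta_{ab}(t)\|\lesssim\delta(t). \tag{17}
$$

The operators $U,\mathsf G,\mathsf T,\mathsf Q$ are $\tilde O(1)$ on $H^{16}$. So Lemma 7 gives

$$
\|(1-\Pi)\Delta_1\|\le\rho^4\|(H^++H^-)^8\Delta_1\|\lesssim\rho^2 . \tag{18}
$$

Cut $[0,t]$ into $\tilde O(\rho^{-1/2})$ intervals $I$ of length at most $\rho^{-1/2}$, with the interventions at endpoints. On each of them let $\Upsilon$ solve

$$
i\partial_t\Upsilon=(H_f+U)\Upsilon+\Delta_1,
$$

starting from $0$. By (17), (18), Lemma 13 and the Cauchy–Schwarz inequality,

$$
\sum_I\sup_I\|\Upsilon\|\lesssim\rho^{-1/8}\rho^{-1/4}\Big(\int_0^t\delta^2\Big)^{1/2}+\rho^2t\lesssim\rho^{1/8}. \tag{19}
$$

Apply Corollary 5 on each interval to $F=\Psi+\Upsilon$. Its defect is

$$
(\mathbb H-i\partial_t)F=\Delta_2+i\rho K1_{n>N}\Psi+\tilde O(\sqrt\rho\,\|\Upsilon\|).
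$$

At the end of the interval, discard $\Upsilon$ at a cost of $2\|\Upsilon\|$. The interventions are contractions commuting with $\mathcal W$, so they do not increase the error.

Since $\sqrt\rho\,|I|\le1$, all the terms involving $\Upsilon$ are controlled by (19). The term $\rho\int\max\|w_{ab}\Psi\|$ is $\tilde O(\sqrt\rho)$ by Lemma 8. Using Lemma 11, the total error is at most

$$
2\rho t_*K\exp(-\lambda^{3/5}/6)+\tilde O(\rho^{1/8}).\qquad∎
$$

**Proof of Theorem 12.** Take $c=1/(5\Gamma_*)$, and put $\langle A\rangle=\sum_{n\le N}\langle A\rangle_n$. The map $\mathcal W$ commutes with the operators on $\mathcal E\otimes\mathcal H_0$. By Proposition 14 and Lemmas 3 and 11, the functional $\langle\cdot\rangle$ thus represents $\varrho_R(t)$ in the interaction picture, up to $C\exp(-\lambda^{3/5}/7)$ as $R\to\infty$.

Sum Proposition 10 over $n\le N$. The terms in $\Gamma'$ cancel, apart from a boundary term that Lemma 11 controls. We get

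$$
\frac d{ds}\langle A\rangle=\rho\,\langle i\Lambda^*A-iA\Lambda+\mathcal R_s(A)\rangle+O(e(s)\|A\|),\qquad\int_0^{t_*}e\le\exp(-\lambda^{3/5}/4). \tag{20}
$$

Fix a contraction $A$ at the final time $t$, and evolve it backwards by the Markovian model in the interaction picture:

$$
A'(s)=-\rho\,\big(i\Lambda^*A(s)-iA(s)\Lambda+L(s)^*A(s)L(s)\big),
$$

with the adjoint conjugations at the interventions. Then $\|A(s)\|\le1$, and $\langle A(s)\rangle$ is continuous at the interventions. By (20),

$$
\frac d{ds}\langle A(s)\rangle=\rho\,\big\langle\mathcal R_s(A(s))-L(s)^*A(s)L(s)\big\rangle+O(e(s)).
$$

On each interval $I$ of the previous proof, $A(s)$ and the functional $\langle\cdot\rangle$ vary in norm by at most $C(\rho|I|+\int_Ie)$. Freeze both and apply Lemma 2. The variation of $\langle A(s)\rangle$ over $I$ is at most

$$
C\Big(\rho|I|^{1/2}+\rho^2|I|^2+\int_Ie\Big).
$$

The sum over $I$ is $\tilde O(\rho^{1/4})+C\int_0^te$. Since $\langle\psi,A(0)\psi\rangle$ is the Markovian expectation of $A$, the theorem follows. ∎

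### V.2 Linear Boltzmann equation and diffusion

Let $(P_\theta)_{\theta\ge0}$ be the jump process with the bounded generator

$$
\mathcal B\varphi(P)=\int dp\,\mu(p)\frac{|\kappa|}{m_*}\int_{S^2}de\ |f_{\rm sc}(|\kappa|e,\kappa)|^2\,\big(\varphi(P+\kappa-|\kappa|e)-\varphi(P)\big).
$$

Writing the constraint $\omega=0$ in polar coordinates shows that

$$
\mathcal B\varphi(P)=\int|L(P;q,p_\perp)|^2\big(\varphi(P-q)-\varphi(P)\big)\,dq\,dp_\perp .
$$

For $\zeta\in\mathbb R^3$ and bounded $\varphi$, put $A_{\zeta,\varphi}=e^{i\zeta\cdot X/2}\varphi(P)e^{i\zeta\cdot X/2}$. Its expectation is the integral of the Wigner function against $e^{i\zeta\cdot x}\varphi(P)$. Put

$$
\varphi_{\theta,\zeta}(P)=\mathbb E_P\Big[\exp\Big(\frac{i\zeta}M\cdot\int_0^\theta P_s\,ds\Big)\varphi(P_\theta)\Big].
$$

**Corollary 15.** *Let $k=0$, $|\varphi|\le1$, $|\rho\zeta|\le1$ and $\theta\le c\log\log(1/\rho)$. Then*

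$$
\limsup_{R\to\infty}\big|\operatorname{tr}\big(\varrho_R(\theta/\rho)A_{\rho\zeta,\varphi}\big)-\langle\psi,A_{\rho\zeta,\varphi_{\theta,\zeta}}\psi\rangle\big|\le e^{-\sqrt{\log(1/\rho)}}+C\theta|\rho\zeta|^{1/5}.
$$

This is the weak form of the linear Boltzmann equation $\partial_\theta F+M^{-1}P\cdot\nabla F=\mathcal B^*F$, for the Wigner function in the variables $(\rho x,P)$.

**Proof.** Put $\zeta'=\rho\zeta$ and $P^\pm=P\pm\zeta'/2$. The generator (4) preserves the form $A_{\zeta',\varphi}$. It sends $\varphi$ to

$$
\begin{aligned}
&\Big(\frac{i\zeta'\cdot P}M+i\rho\bar\Lambda(P^+)-i\rho\Lambda(P^-)\Big)\varphi(P)\\
&\qquad+\rho\int\bar L(P^+;q,p_\perp)\,L(P^-;q,p_\perp)\,\varphi(P-q)\,dq\,dp_\perp .
\end{aligned}
$$

By Lemma 2, this operator differs from $\rho\,(i\zeta\cdot P/M+\mathcal B)$ by at most $C\rho|\zeta'|^{1/5}$ on $L^\infty$. Both generate contractions. The Duhamel formula and Theorem 12 conclude the proof. ∎

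Diffusion for the quantum linear Boltzmann equation itself was studied in [Cla]. Theorem 12 allows $\theta\to\infty$, so it gives diffusion for the Hamiltonian dynamics.

**Corollary 16.** *Suppose $V_0\ne0$. There is $d_*\in(0,\infty)$ with the following property. For any fixed initial vector $\psi$, without interventions, and any $\theta=\theta(\rho)\to\infty$ with $\theta\le c\log\log(1/\rho)$,*

$$
\lim_{\rho\to0}\ \limsup_{R\to\infty}\Big|\operatorname{tr}\Big(\varrho_R(\theta/\rho)\,e^{i\rho\,\zeta\cdot X/\sqrt\theta}\Big)-e^{-d_*|\zeta|^2}\Big|=0 .
$$

**Proof.** Give $P$ the law $\pi\propto e^{-\beta P^2/2M}$, and give $p$ the law $\mu$, independently. A collision preserves $P+p$ and $|\kappa|$, and moves $\kappa$ on its sphere by a symmetric, rotation invariant kernel. So the jump process is reversible for $\pi$. On each sphere, the coordinates of $\kappa$ are eigenfunctions with eigenvalue $-\Gamma_{\rm tr}$, where

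$$
\Gamma_{\rm tr}=\frac{|\kappa|}{m_*}\int_{S^2}\Big(1-\frac{e\cdot\kappa}{|\kappa|}\Big)|f_{\rm sc}(|\kappa|e,\kappa)|^2de .
$$

We claim that $\Gamma_{\rm tr}\ge C^{-1}|\kappa|\langle\kappa\rangle^{-4}$. For large $\kappa$ this follows from $F_\kappa\to V_0$. For bounded $\kappa$ it is enough, by continuity, that $f_{\rm sc}$ does not vanish identically at any energy.

Up to a constant, $f_{\rm sc}(\kappa',\kappa)$ equals $\langle V_0^{1/2}e^{i\kappa'\cdot r},(1+B)^{-1}V_0^{1/2}e^{i\kappa\cdot r}\rangle$, where $B$ is the compact Birman–Schwinger operator. At zero energy $B\ge0$. At positive energy $\|B\|<1$ on high angular momenta. In both cases some partial amplitude is nonzero, which proves the claim.

In particular, an invariant function of the process is constant on almost every sphere, so the process is ergodic. Since $p$ has mean zero, the Cauchy–Schwarz inequality for the Dirichlet form on each sphere gives

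$$
|\mathbb E[P_1\varphi(P)]|^2=\frac{M^2}{m_*^2}\,|\mathbb E[\kappa_1\varphi(P)]|^2\le C\,\mathbb E\big[\kappa_1^2/\Gamma_{\rm tr}\big]\,\langle\varphi,-\mathcal B\varphi\rangle_\pi .
$$

Here the subscript $1$ denotes the first coordinate. The expectation on the right is finite, so the coordinates of $P$ have finite $H_{-1}$ norm.

We now use the Kipnis–Varadhan theorem ([K-V]; [KLO], chapter 2). For an ergodic reversible process and $F\in L^2\cap H_{-1}$, the law of $\theta^{-1/2}\int_0^\theta F(P_s)\,ds$ converges to the centred Gaussian of variance $2\|F\|_{-1}^2$, in $\pi$-probability with respect to the starting point.

Take $\varphi=1$. By isotropy, $\varphi_{\theta,\zeta/\sqrt\theta}\to e^{-d_*|\zeta|^2}$ boundedly and in measure, with $0<d_*<\infty$. The corresponding operators in Corollary 15 converge strongly to this constant. The momentum cutoff on $\psi$ costs $o(1)$, and the result follows. ∎
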